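\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[centering,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{prb}[thm]{Open Problem}
\newcommand{\reptitle}{}
\newtheorem*{repinner}{\reptitle}
\newenvironment{repthm}[1]{\renewcommand{\reptitle}{Theorem~\ref{#1}}\begin{repinner}}{\end{repinner}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}[1]{\overline{M}_{0,#1}}
\newcommand{\Psef}{\overline{\mathrm{Eff}}}
\newcommand{\defeq}{\stackrel{\rm def}{=}}
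\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\pr}{pr}

\title[Effective divisors on $\M{n}$]{Polynomials on the cube and\\ effective divisors on the moduli space of stable rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a universality theorem for effective divisors on the moduli space $\M{n}$. If $X$ is the blow-up of a projective space at finitely many $\Q$-points, then for some $n$ the pseudoeffective cone of $X$ is both a linear section and a linear projection of that of $\M{n}$, and the Cox ring of $X$ is a Veronese subring of that of $\M{n}$. The same holds for arrangements of linear subspaces, in all characteristics at once.

Two questions about the shape of the pseudoeffective cone are settled as a consequence. For $n\ge 12$, no two characteristics give the same cone. For $n\ge 14$, the cone in characteristic zero has a circular section, and hence uncountably many extremal rays. The proofs rest on a linear system on $\M{2r+2}$ whose sections are the polynomials in $r$ variables, and for which boundary divisors measure vanishing along the faces of the $r$-cube.
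\end{abstract}
\maketitle

The moduli space $\M{n}$ of stable rational curves with $n$ marked points is a smooth projective variety of a very combinatorial kind. It is defined over $\Z$, it is stratified by trees, and its Picard group and intersection ring are the same over every field \cite{Kapranov,Keel}. It was long hoped that its effective divisors would have an equally combinatorial description. The problem of finding one goes back to a question of Fulton, who asked whether the boundary divisors generate the effective cone.

They do not, as Keel and Vermeire found \cite{Vermeire}, although for $n=6$ it suffices to add the divisors that they constructed \cite{HT}. Castravet and Tevelev proposed a longer list of generators, indexed by hypertrees \cite{CThyper}. Further divisors were then discovered by Opie \cite{Opie} and by Doran, Giansiracusa and Jensen \cite{DGJ}. Answering a question of Hu and Keel \cite{HK}, Castravet and Tevelev proved that the Cox ring of $\M{n}$ is not finitely generated in characteristic zero when $n$ is large \cite{CT}, and the bound was lowered to $n\ge 10$ in \cite{GK,HKL}. Castravet, Laface, Tevelev and Ugaglia showed that the pseudoeffective cone is not polyhedral for $n\ge 10$, in any characteristic \cite{CLTU}. Over the complex numbers, Mullane extended this to $n\ge 8$ \cite{Mullane}.

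These results rule out a finite list of generators. They leave room for an infinite one, and so the following questions remain. Is the pseudoeffective cone generated by classes of divisors, or at least by countably many rays? For given $n$, do only finitely many cones occur as the characteristic varies? And which cones can be found inside it?

In this paper we answer the first two questions in the negative. Both answers come from an answer to the third: the effective divisors on the spaces $\M{n}$ are as complicated as those on an arbitrary blow-up of projective space at rational points.

{\setcounter{tocdepth}{1}\tableofcontents}

\section*{The main theorems.}

Throughout, $k$ is an algebraically closed field. We write $\Psef(X)$ for the pseudoeffective cone of a variety $X$. For $\M{n}$ this cone depends only on the characteristic $p\ge 0$ of $k$, and we denote it by $\Psef_p(\M{n})$. All these cones lie in the same space $\Pic(\M{n})\otimes\R$.

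\subsection*{Universality.} Let $\Lambda=(\Lambda_1,\dots,\Lambda_t)$ be a list of subgroups of $\Z^{d+1}$, and let $L_j\subset k^{d+1}$ be the span of the image of $\Lambda_j$. The \emph{interpolation algebra} $R_k(\Lambda)$ is the $\Z^{1+t}$-graded algebra whose piece of degree $(m;m_1,\dots,m_t)$ consists of the forms of degree $m$ that have multiplicity at least $m_j$ along each $L_j$. If $d\ge2$ and the $L_j$ are distinct points of $\PP^d$, this is the Cox ring of the blow-up at those points.

\begin{repthm}{thm:univ}
For every $\Lambda$ there are an integer $n$ and homomorphisms
\[\Z^{1+t}\ \xrightarrow{\ \varphi\ }\ \Pic(\M{n})\ \xrightarrow{\ \psi\ }\ \Z^{1+t},\qquad \psi\varphi=\mathrm{id},\]
such that over every $k$ we have $R_k(\Lambda)\cong\bigoplus_{\gamma}H^0(\M{n},\varphi(\gamma))$, and $\psi$ takes effective classes to degrees in which $R_k(\Lambda)$ is nonzero.
\end{repthm}

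The closest earlier result is the reduction of \cite{CT,CLTU}, which passes from $\M{n}$ through the Losev--Manin space to toric varieties blown up at a single point. Our construction is independent of that one, and it allows any number of points or subspaces, in any rational position. The statement belongs to the tradition of Mn\"ev's universality theorem \cite{Mnev} and Vakil's Murphy's law \cite{Vakil}, neither of which is used.

\subsection*{Dependence on the characteristic.} That divisors on $\M{n}$ can be sensitive to the ground field is not new. It was observed for the Cox ring in \cite{DGJ}, and the surfaces studied in \cite{CLTU} have polyhedral effective cones modulo some primes and not modulo others. We show that a single moduli space tells all characteristics apart.

\begin{repthm}{thm:char}
Let $n\ge 12$. Then the cones $\Psef_p(\M{n})$, for $p=0,2,3,5,7,\dots$, are pairwise distinct.
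\end{repthm}

We also determine the sets of characteristics in which a class can be pseudoeffective, see Corollary~\ref{cor:sets}.

\subsection*{Circular sections.} By a \emph{circular cone} we mean one half of the set $\{q\ge0\}$, where $q$ is a quadratic form of signature $(1,s)$ with $s\ge2$.

\begin{repthm}{thm:round}
Let $n\ge 14$. Then some $7$-dimensional rational subspace meets $\Psef_0(\M{n})$ in a circular cone. In particular, $\Psef_0(\M{n})$ has uncountably many extremal rays, and the cone generated by the effective divisors is not closed.
\end{repthm}

We know of no earlier proof that this cone has even one irrational extremal ray.

\section*{Polynomials on the cube.}

All three theorems come from one observation. Call the marked points $\infty,z,x_1,y_1,\dots,x_r,y_r$, and consider the $r$ cross-ratios
\[s_i\ =\ \frac{x_i-z}{x_i-y_i}.\]
When $z$ collides with $x_i$ we get $s_i=0$, and when it collides with $y_i$ we get $s_i=1$. Hence the boundary divisors along which $z$ meets at most one point of each pair are indexed by faces of the cube $\{0,1\}^r$. We show in Theorem~\ref{thm:cube} that the polynomials of degree at most $m$ in the $s_i$ form a \emph{complete} linear system on $\M{2r+2}$. Every interpolation problem on the faces of a cube thereby becomes a question about one line bundle on the moduli space. Arbitrary rational configurations are then obtained by projecting the cube from some of its vertices.

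\section*{Plan for the paper.}

Section~\ref{sec:basic} collects the background, and Section~\ref{sec:cube} contains the theorem on the cube. We deduce universality in Section~\ref{sec:univ}. In Section~\ref{sec:lines} we review the geometry of the plane blown up along three concurrent lines, which we apply in Sections~\ref{sec:char} and~\ref{sec:round}. We close with some remarks and open problems.

\part{Polynomials on the cube}

\section{Some basic facts on multiplicities and divisors.}\label{sec:basic}

\subsection{The degree along a subspace.} Let $F$ be a nonzero polynomial and $A$ an affine subspace. The \emph{multiplicity} $\mult_AF$ is the largest $\mu$ such that $F$ lies in the $\mu$-th power of the ideal of $A$. It equals the order of vanishing of $F$ at a general point of $A$, and it is a lower bound for the order at every point of $A$.

Now let $F$ be a form on a vector space $U$, and let $A$ be a linear subspace. We set
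\[\deg_AF\ \defeq\ \deg F-\mult_AF.\]
In coordinates $(a,b)$ with $A=\{b=0\}$, this is the largest degree in $a$ of a monomial of $F$. Equivalently, it is the degree of $F(x+a)$ as a polynomial in $a\in A$, where $x$ is a variable point of $U$.

\begin{lem}\label{lem:deg}
Let $F$ be a nonzero form on $U$, and let $A,B\subset U$ be linear subspaces.
\begin{compactenum}[\rm (1)]
\item $\deg_{A+B}F\le\deg_AF+\deg_BF$.
\item $\deg_AF=0$ if and only if $F$ is pulled back from $U/A$.
\item Let $\lambda:U'\to U$ be linear, with $F\circ\lambda\neq0$, and let $A'\subset U'$ be a subspace with $\lambda(A')\subset A$. Then $\deg_{A'}(F\circ\lambda)\le\deg_AF$. Equality holds if $\lambda$ is onto and $\lambda(A')=A$.
\end{compactenum}
\end{lem}

\begin{proof}
For (1), look at the monomials of $F$ in a basis of $U$ that contains bases of both $A$ and $B$. Claims (2) and (3) follow from the description by $F(x+a)$.
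\end{proof}

\subsection{Kapranov's model.} Denote one marked point by $\infty$, and let $N$ be the set of the other $n-1$ points. For $S\subset N$, let $\Delta_S\subset k^N/k(1,\dots,1)$ be the subspace on which the coordinates in $S$ agree.

\begin{thm}[Kapranov \cite{Kapranov}; see \cite{Hassett,DGJ} for arbitrary characteristic]\label{thm:kap}
The space $\M{n}$ is obtained from $\PP(k^N/k(1,\dots,1))$ by blowing up the strict transforms of the $\PP(\Delta_S)$, $3\le|S|\le|N|-1$, in order of increasing dimension.
\end{thm}

Thus $\Pic(\M{n})$ has a basis consisting of the hyperplane class $H$ and the irreducible exceptional divisors $E_S$, which are boundary divisors. This basis identifies the Picard groups over different fields. Moreover,
\begin{equation}\label{eq:sections}
H^0\Big(\M{n},\,dH-\sum m_SE_S\Big)\ =\ \{\text{forms $f$ of degree $d$ with }\mult_{\Delta_S}f\ge m_S\text{ for all }S\}.
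\end{equation}
The conditions with $m_S\le0$ are empty. The right hand side is the solution space of a system of linear equations with integer coefficients. Its dimension therefore depends only on the characteristic, and is smallest in characteristic zero. In particular, $\Psef_0(\M{n})\subset\Psef_p(\M{n})$.

\begin{lem}\label{lem:forget}
Let $n'\ge n$. Pullback along the forgetful map is an injection $\Pic(\M{n})\to\Pic(\M{n'})$ that does not depend on $k$. The preimage of $\Psef_p(\M{n'})$ is $\Psef_p(\M{n})$.
\end{lem}

\begin{proof}
Boundary divisors generate the Picard group, and they pull back to sums of boundary divisors by a rule that does not involve $k$ \cite{Keel}. Pullback preserves pseudoeffectivity. Intersecting with $n'-n$ general very ample divisors and pushing forward also preserves it, and this returns a fixed positive multiple of the original class.
\end{proof}

\subsection{Effective retracts.} Let $R=\bigoplus_{\gamma\in\Gamma}R_\gamma$ be an algebra graded by a lattice $\Gamma$. A degree $\gamma$ is \emph{effective} if $R_\gamma\neq0$. We write $\Psef(R)\subset\Gamma\otimes\R$ for the closed convex cone generated by the effective degrees. For the Cox ring $\Cox(X)=\bigoplus_{D\in\Pic X}H^0(X,D)$ of a smooth projective rational variety, this is $\Psef(X)$.

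\begin{dfn}
Let $R$ and $R'$ be graded by $\Gamma$ and $\Gamma'$. We call $R$ an \emph{effective retract} of $R'$ if there are homomorphisms $\varphi:\Gamma\to\Gamma'$ and $\psi:\Gamma'\to\Gamma$ with $\psi\varphi=\mathrm{id}$ such that
\begin{compactenum}[\rm (1)]
\item $R\cong\bigoplus_{\gamma\in\Gamma}R'_{\varphi(\gamma)}$ as graded algebras, and
\item $\psi$ takes effective degrees to effective degrees.
\end{compactenum}
\end{dfn}

The relation is transitive. Both $\varphi$ and $\psi$ preserve effective degrees, so by continuity
\begin{equation}\label{eq:retract}
\Psef(R)\ =\ \varphi^{-1}\big(\Psef(R')\big)\ =\ \psi\big(\Psef(R')\big).
\end{equation}
Condition (1) alone would not give this, since a linear section of a closure can be larger than the closure of the section.

\section{The cube inside the moduli space.}\label{sec:cube}

Fix $r\ge2$. By a \emph{face} $Q$ we mean a face of the cube $\{0,1\}^r$ of codimension at least two. It is given by disjoint sets $I_0,I_1\subset\{1,\dots,r\}$ with $|I_0|+|I_1|\ge2$, and its affine span is
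\[A_Q\ =\ \{s\in k^r:\ s_i=0\text{ for }i\in I_0,\ \ s_i=1\text{ for }i\in I_1\}.\]
Let $\Gamma_r$ be the lattice of tuples $(m;\mu)$, where $\mu=(\mu_Q)$ has one entry for each face. The \emph{cube algebra} $P_r$ is the $\Gamma_r$-graded algebra with pieces
\[P_r(m;\mu)\ \defeq\ \{F\in k[s_1,\dots,s_r]:\ \deg F\le m,\ \ \mult_{A_Q}F\ge\mu_Q\text{ for all }Q\}.\]

\begin{thm}\label{thm:cube}
The cube algebra $P_r$ is an effective retract of $\Cox(\M{2r+2})$, by maps $\varphi$ and $\psi$ that do not depend on $k$.
\end{thm}

We first write down the two maps, and then verify one condition for each of them.

\subsection{Preliminaries to the proof.} Let $N=\{z,x_1,y_1,\dots,x_r,y_r\}$. We use the subsets
\[T_0\defeq N\setminus\{z\},\qquad T_i\defeq N\setminus\{x_i,y_i\}\ \ (1\le i\le r),\qquad S(Q)\defeq\{z\}\cup\{x_i:i\in I_0\}\cup\{y_i:i\in I_1\}.\]
They are distinct, and each has between $3$ and $|N|-1$ elements. Normalize $z=0$, so that the forms in \eqref{eq:sections} become forms in the $2r$ variables $x_i,y_i$. Then
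\begin{compactitem}[$\bullet$]
\item $\Delta_{T_0}$ is the line spanned by $(1,\dots,1)$,
\item $\Delta_{T_i}$ is the coordinate plane of $x_i$ and $y_i$, for $i\ge1$, and
\item $\Delta_{S(Q)}$ is given by $x_i=0$ for $i\in I_0$ and $y_i=0$ for $i\in I_1$.
\end{compactitem}
Define
\begin{align*}
\varphi(m;\mu)\ &\defeq\ m\Big(rH-(r-1)\sum_{i=0}^rE_{T_i}\Big)-\sum_Q\mu_QE_{S(Q)},\\
\psi\Big(dH-\sum m_SE_S\Big)\ &\defeq\ \Big(\sum_{i=1}^r(d-m_{T_i})-m_{T_0}\,;\ (m_{S(Q)})_Q\Big).
\end{align*}
Since $rm-(r-1)m=m$, we have $\psi\varphi=\mathrm{id}$.

Finally, put $u_i=x_i-y_i$ and $s_i=x_i/u_i$. On the open set $\Omega$ where all $u_i$ are nonzero we have $x_i=s_iu_i$ and $y_i=(s_i-1)u_i$. Hence $(s,u)$ identifies $\Omega$ with $k^r\times(k^\ast)^r$, and
\begin{equation}\label{eq:product}
\Delta_{S(Q)}\cap\Omega\ =\ A_Q\times(k^\ast)^r.
\end{equation}

\subsection{A complete linear system.}

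\begin{lem}\label{lem:phi}
The map $F\mapsto(u_1\cdots u_r)^mF(s)$ is an isomorphism of $P_r(m;\mu)$ with $H^0(\M{2r+2},\varphi(m;\mu))$.
\end{lem}

\begin{proof}
Both sides vanish if $m<0$, so let $m\ge0$, and let $f$ be a nonzero form of degree $rm$. For $i\ge1$, the condition $\mult_{\Delta_{T_i}}f\ge(r-1)m$ says that $f$ has degree at most $m$ in the pair $x_i,y_i$. These $r$ conditions hold together exactly when $f$ is homogeneous of degree $m$ in every pair, that is, when
\[f\ =\ \sum_{\alpha\in\{0,\dots,m\}^r}c_\alpha\prod_ix_i^{\alpha_i}u_i^{m-\alpha_i}\ =\ (u_1\cdots u_r)^mF(s),\qquad F=\sum_\alpha c_\alpha s^\alpha.\]

A nonzero point of $\Delta_{T_0}$ has $x_i=\tau\ne0$ and $u_i=0$ for all $i$. In the local coordinates $x_i-\tau$ and $u_i$, the lowest order part of $f$ at this point is
\[\tau^{\deg F}\sum_{|\alpha|=\deg F}c_\alpha\prod_iu_i^{m-\alpha_i}\ \neq\ 0.\]
Therefore $\mult_{\Delta_{T_0}}f=rm-\deg F$, and the condition along $\Delta_{T_0}$ says that $\deg F\le m$. Every polynomial $F$ of degree at most $m$ arises in this way, since its exponents are at most $m$.

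Finally, $u_1\cdots u_r$ is a unit on $\Omega$, so \eqref{eq:product} gives $\mult_{\Delta_{S(Q)}}f=\mult_{A_Q}F$.
\end{proof}

\subsection{Restricting an arbitrary divisor.} To go back from the moduli space to the cube, we restrict to a general member of a family of rational sections of the map $(x,y)\mapsto s$. The sections are chosen so that the hyperplane at infinity is sent to the point $(1,\dots,1)$.

\begin{lem}\label{lem:psi}
If $dH-\sum m_SE_S$ is effective, then so is its image under $\psi$.
\end{lem}

\begin{proof}
Let $f$ be a nonzero form as in \eqref{eq:sections}. For $c\in k^r$, let $\sigma_c$ be the rational map
\[s\ \longmapsto\ (x,y),\qquad x_i=\frac{s_i}{s_i+c_i},\qquad y_i=\frac{s_i-1}{s_i+c_i},\]
and set
\[F_c(s)\ \defeq\ f(\sigma_c(s))\ \prod_{i=1}^r(s_i+c_i)^{d-m_{T_i}}.\]
This is a polynomial, because $f$ has degree at most $d-m_{T_i}$ in the pair $x_i,y_i$. In the coordinates $(s,u)$, the map $\sigma_c$ is given by $u_i=1/(s_i+c_i)$. The images of the maps $\sigma_c$ therefore cover $\Omega$, and $F_c\neq0$ for general $c$. Fix such a $c$, with all $c_i\notin\{0,-1\}$.

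To bound the degree of $F_c$, take a general $w\in k^r$ and expand in $1/\tau$ along the line $s=\tau w$. Each coordinate of $\sigma_c(\tau w)$ is $1+O(1/\tau)$, and $f$ vanishes to order at least $m_{T_0}$ at $(1,\dots,1)$. Hence $f(\sigma_c(\tau w))=O(\tau^{-m_{T_0}})$, and
\[\deg F_c\ \le\ \sum_{i=1}^r(d-m_{T_i})-m_{T_0}.\]

Since $c_i\notin\{0,-1\}$, the map $\sigma_c$ is regular at a general point of each $A_Q$. It takes $A_Q$ into $\Delta_{S(Q)}$. Consequently $\mult_{A_Q}F_c\ge m_{S(Q)}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:cube}}]
The isomorphisms of Lemma~\ref{lem:phi} respect products, which gives the first condition for an effective retract. The second is Lemma~\ref{lem:psi}.
\end{proof}

\part{Effective divisors on the moduli space}

\section{The universality theorem.}\label{sec:univ}

Interpolation algebras have been a source of examples since Nagata's solution of Hilbert's fourteenth problem \cite{Nagata}, see also \cite{Mukai,Totaro}. We now show that all those defined over $\Z$ occur in the moduli space.

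\begin{thm}\label{thm:univ}
For every list $\Lambda=(\Lambda_1,\dots,\Lambda_t)$ of subgroups of $\Z^{d+1}$ there is an $n$ such that $R_k(\Lambda)$ is an effective retract of $\Cox(\M{n})$, by maps $\varphi$ and $\psi$ that do not depend on $k$.
\end{thm}

The value of $n$ is governed by the following notion.

\begin{dfn}
A \emph{cubical model} of $\Lambda$ of size $r\ge2$ consists of
\begin{compactitem}[$\bullet$]
\item a surjective homomorphism $\pi:\Z^r\to\Z^{d+1}$,
\item a set of vertices $V\subset\{0,1\}^r$ that contains $0$ and generates $\ker\pi$, and
\item distinct faces $Q_1,\dots,Q_t$, none of them an element of $V$, such that $\Lambda_j$ is generated by the images of the vertices of $Q_j$.
\end{compactitem}
\end{dfn}

\begin{lem}\label{lem:model}
Every $\Lambda$ has a cubical model.
\end{lem}

\begin{proof}
Choose a box $B=\{-b,\dots,b\}^{d+1}$, $b\ge1$, that contains a nonempty generating set of each $\Lambda_j$. Let $w_1,\dots,w_r$ consist of $t+3$ copies of $B$, and put $\pi(e_i)=w_i$. Let $V$ be the set of all vertices in $\ker\pi$.

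Consider the group $\Z^r/\langle V\rangle$. There the basis vectors with $w_i=0$ vanish. All copies of a nonzero $w\in B$ have the same class $[w]$, namely the negative of the class of any copy of $-w$. If $w$, $w'$ and $w+w'$ lie in $B$, then three distinct indices carrying $w$, $w'$ and $-w-w'$ give the relation $[w+w']=[w]+[w']$. Hence the group is generated by the classes of the $d+1$ unit vectors. It maps onto $\Z^{d+1}$, so this map is an isomorphism, and $V$ generates $\ker\pi$.

For $Q_j$, take the face through $0$ whose free coordinates correspond to the chosen generators of $\Lambda_j$ in the $j$-th copy of $B$.
\end{proof}

\begin{prp}\label{prp:model}
If $\Lambda$ has a cubical model of size $r$, then $R_k(\Lambda)$ is an effective retract of $\Cox(\M{2r+2})$, by maps that do not depend on $k$.
\end{prp}

\begin{proof}
By Theorem~\ref{thm:cube} it suffices to exhibit $R_k(\Lambda)$ as an effective retract of $P_r$. Let $\varphi'(m;m_1,\dots,m_t)$ be the degree $(m;\mu)$ with $\mu_v=m$ for $v\in V$, with $\mu_{Q_j}=m_j$, and with $\mu_Q=0$ for all other faces. Let
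\[\psi'(m;\mu)\ \defeq\ (m;\ \mu_{Q_1}-\delta,\ \dots,\ \mu_{Q_t}-\delta),\qquad\text{where}\quad\delta\defeq\sum_{v\in V}(m-\mu_v).\]
Then $\psi'\varphi'=\mathrm{id}$.

We homogenize, and regard an element of $P_r(m;\mu)$ as a form $F$ of degree $m$ on $k\oplus k^r$. For a face $Q$, let $\widehat Q$ be the span of the vectors $(1,v)$, where $v$ runs over the vertices of $Q$. The conditions on $F$ now read $\deg_{\widehat Q}F\le m-\mu_Q$. Define $\widehat\pi:k\oplus k^r\to k^{d+1}$ by $\widehat\pi(h,s)=\pi(s)$. It maps $\widehat Q_j$ onto $L_j$. Since $\pi$ splits over $\Z$ and $0\in V$, its kernel is $K=\sum_{v\in V}\widehat v$, in every characteristic.

In the degree $\varphi'(m;m_1,\dots,m_t)$, the conditions at the vertices in $V$ say that $\deg_KF=0$, by Lemma~\ref{lem:deg}(1). This means that $F=G\circ\widehat\pi$ for a form $G$ of degree $m$. By Lemma~\ref{lem:deg}(3) we then have $\deg_{\widehat Q_j}F=\deg_{L_j}G$. Hence $G\mapsto G\circ\widehat\pi$ is the required isomorphism of algebras.

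It remains to see that $\psi'$ preserves effective degrees. Let $F\in P_r(m;\mu)$ be nonzero. Pick a point outside $K$ at which $F$ does not vanish, and a linear section $\iota$ of $\widehat\pi$ whose image contains this point. Then $G=F\circ\iota$ is a nonzero form of degree $m$. As $\iota(L_j)\subset K+\widehat Q_j$, Lemma~\ref{lem:deg} gives
\[\deg_{L_j}G\ \le\ \deg_{K+\widehat Q_j}F\ \le\ \delta+m-\mu_{Q_j}.\]
In other words, $\mult_{L_j}G\ge\mu_{Q_j}-\delta$, as desired.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:univ}}]
Combine Lemma~\ref{lem:model} and Proposition~\ref{prp:model}.
\end{proof}

Since subspaces of any dimension are allowed, we can also reach points in generic position, which are the subject of the conjectures of Nagata and of Segre--Harbourne--Gimigliano--Hirschowitz.

\begin{cor}\label{cor:generic}
Let $d\ge2$, and let $X$ be the blow-up of $\PP^d$ at $t$ points whose affine coordinates are independent variables over $k$. Then for some $n$ there is a homomorphism $\Pic(\M{n})\to\Pic(X)$ that maps the set of effective classes onto the set of effective classes.
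\end{cor}

\begin{proof}
Use coordinates $(h,x,p_1,\dots,p_t)$ on $\Z\oplus\Z^d\oplus(\Z^d)^t$. Let $\Lambda_0=\{h=0,\ p_1=\dots=p_t=0\}$ and $\Lambda_j=\{x=p_j\}$. A nonzero form in degree $(m;m_0,m_1,\dots,m_t)$ has degree at most $m-m_0$ in $x$. Setting $h=1$, we obtain a nonzero polynomial in $x$ over $k(p_1,\dots,p_t)$ with multiplicity at least $m_j$ at $p_j$. Conversely, such a polynomial yields such a form, for some $m$, once we clear denominators and homogenize. Hence
\[(m;m_0,m_1,\dots,m_t)\ \longmapsto\ (m-m_0;m_1,\dots,m_t)\]
maps the effective degrees onto the effective classes of $X$. Compose it with the map $\psi$ of Theorem~\ref{thm:univ}.
\end{proof}

\section{Points on three concurrent lines.}\label{sec:lines}

For the two applications we need surfaces with small cubical models. We take them from the classical theory of anticanonical rational surfaces, for which see \cite{Harbourne}. The facts that we use about them are elementary, and we include the proofs.

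Let $\mathcal A,\mathcal B,\mathcal C$ be finite sets of integers, each of which injects into $k$. Let $X$ be the blow-up of $\PP^2$, with coordinates $(x:y:z)$, at the points
\[(a:1:0),\ a\in\mathcal A,\qquad(b:0:1),\ b\in\mathcal B,\qquad(c:1:1),\ c\in\mathcal C.\]
These lie on three lines through $o=(1:0:0)$. Denote the strict transforms of the lines by $D_1,D_2,D_3$. Then $D_i\cdot D_j=1$ for $i\neq j$, and $D\defeq D_1+D_2+D_3$ is an anticanonical divisor, isomorphic to a plane cubic. On $X$, we let $H$ denote the class of a line and $E_P$ the exceptional curve over $P$. For a class $Z=mH-\sum m_PE_P$, we write $m_a$, $m_b'$, $m_c''$ for the coefficients $m_P$ on the three lines, and set
\[\rho(Z)\ \defeq\ \sum_{c\in\mathcal C}m''_c\,c-\sum_{a\in\mathcal A}m_a\,a-\sum_{b\in\mathcal B}m'_b\,b\ \in\ \Z.\]
Note that $Z$ is orthogonal to $D_1,D_2,D_3$ exactly when the $m_P$ on each line sum to $m$.

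\begin{lem}\label{lem:rho}
Let $Z=mH-\sum m_PE_P$.
\begin{compactenum}[\rm (1)]
\item If $Z$ is the class of a curve disjoint from $D$, then $m>0$, all $m_P\ge0$, and $\rho(Z)=0$ in $k$.
\item If $Z$ is orthogonal to $D_1,D_2,D_3$, all $m_P\ge0$, and $\rho(Z)=0$ in $k$, then $\OO_D(Z)\cong\OO_D$.
\end{compactenum}
\end{lem}

\begin{proof}
Suppose that the $m_P$ are nonnegative and sum to $m$ on each line. We ask for a form $f=\sum_jx^{m-j}f_j(y,z)$ of degree $m$ with
\[f(x,1,0)=\prod_a(x-a)^{m_a},\qquad f(x,0,1)=\prod_b(x-b)^{m'_b},\qquad f(x,1,1)=\prod_c(x-c)^{m''_c}.\]
This prescribes the values of the binary form $f_j$ at $(1,0)$, $(0,1)$ and $(1,1)$. For $j=0$ we take $f_0=1$, and for $j\ge2$ any three values can be attained. For $j=1$ the third value must be the sum of the first two. So $f$ exists if and only if $\rho(Z)=0$ in $k$.

A curve disjoint from $D$ is the strict transform of a plane curve that avoids $o$ and meets the lines only in the points $P$, with intersection multiplicities $m_P$. Its equation, suitably scaled, is such a form $f$. This proves (1). Conversely, $f$ gives a section of $\OO_D(mH)$ with divisor $\sum m_PP$, which proves (2).
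\end{proof}

\begin{lem}\label{lem:size}
Let $q\ge1$. If $\mathcal A,\mathcal B,\mathcal C\subset\{-1,0,\dots,q\}$, then $\Cox(X)$ is an effective retract of $\Cox(\M{2q+8})$, by maps that do not depend on $k$.
\end{lem}

\begin{proof}
Let $r=q+3$. Let $\pi$ send $e_1,\dots,e_q$ to $(1,0,0)$, and the last three basis vectors to $(-1,0,0)$, $(0,1,0)$ and $(0,0,1)$. The kernel is generated by the vertices $e_i+e_{q+1}$, $i\le q$. Each of the vectors $(a,1,0)$, $(b,0,1)$, $(c,1,1)$ is the image of a vertex. Now apply Proposition~\ref{prp:model}.
\end{proof}

\section{Dependence on the characteristic.}\label{sec:char}

On a smooth projective surface, an irreducible curve of negative self-intersection spans an extremal ray of the pseudoeffective cone. Conversely, every extremal ray of negative self-intersection is spanned by such a curve \cite[Lemma~6.2]{Debarre}. The cone therefore remembers the negative curves. We use this to prove the following.

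\begin{thm}\label{thm:char}
Let $n\ge 12$. Then the cones $\Psef_p(\M{n})$, for $p=0,2,3,5,7,\dots$, are pairwise distinct.
\end{thm}

The primes $2$ and $3$ can be detected on the cube itself.

\begin{prp}\label{prp:simplex}
For every $r\ge2$ there is a class in $\Pic(\M{2r+2})$ that is effective if $r-1=0$ in $k$, and that is not pseudoeffective otherwise.
\end{prp}

\begin{proof}
Let $V$ consist of $0$ and the $r$ vertices with exactly one coordinate equal to zero. The vectors $(1,v)$, $v\in V$, have determinant $\pm(r-1)$. Let $\gamma=(1;\mu)$, where $\mu_v=1$ for $v\in V$ and all other entries vanish.

If $r-1=0$ in $k$, then $V$ lies in an affine hyperplane, so $\gamma$ is effective. Otherwise the vectors $(1,v)$ span $k^{r+1}$. By Lemma~\ref{lem:deg}(1), every effective degree $(m;\mu)$ then satisfies the linear inequality $m\le\sum_{v\in V}(m-\mu_v)$, which $\gamma$ violates. By Theorem~\ref{thm:cube} and \eqref{eq:retract}, the class $\varphi(\gamma)$ is as required.
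\end{proof}

For all other primes we use a single configuration of nine points. The underlying phenomenon is that an additive fibre of a rational genus one fibration can have multiplicity $p$ in characteristic $p$, compare \cite{HL}.

\begin{lem}\label{lem:nine}
Let $\mathcal A=\mathcal B=\{-1,0,1\}$ and $\mathcal C=\{-1,0,2\}$, and let $X_p$ be the surface of Section~\ref{sec:lines} in characteristic $p\notin\{2,3\}$. Then the cones $\Psef(X_p)$ are pairwise distinct.
\end{lem}

\begin{proof}
Let $p\neq\ell$ be two such characteristics, labelled so that $p>0$. On both surfaces we have $D_i^2=-2$, $D\cdot D_i=0$ and $\rho(D)=1$. Let $\alpha$ be $H$ minus the three exceptional classes with $a=b=c=0$, and put
\[Z\ \defeq\ pD-\alpha.\]
This class is orthogonal to every $D_i$, and its multiplicities are nonnegative. It satisfies $Z^2=-2$, $Z\cdot H=3p-1$ and $\rho(Z)=p$.

We first show that $Z$ is effective on $X_p$. By Riemann--Roch $\chi(Z)=0$, and by Serre duality $H^2(Z)=0$. So if $H^0(Z)=0$, then $H^1(Z)=0$. By Lemma~\ref{lem:rho}(2) there is an exact sequence
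\[H^1(Z)\ \longrightarrow\ H^1(\OO_D)\ \longrightarrow\ H^2(Z-D)\ \cong\ H^0(-Z)^\ast\ =\ 0.\]
Since $H^1(\OO_D)\neq0$, we conclude that $H^0(Z)\neq0$.

Write an effective divisor of class $Z$ as $Z_1+Z_2$, where $Z_1$ is supported on $D$ and $Z_2$ has no component in $D$. Then $Z_2\cdot D=0$, so $Z_2$ is disjoint from $D$. It follows that $Z_1$ is orthogonal to every $D_i$, which forces $Z_1=jD$. Now $p=j+\rho(Z_2)$, so $p$ divides $j$ by Lemma~\ref{lem:rho}(1). But $3j\le Z\cdot H<3p$, and hence $j=0$.

Thus all components of our divisor are disjoint from $D$. Since $\rho(Z)=p$ is nonzero in characteristic $\ell$, so is $\rho(C)$ for one of these components $C$. We claim that $C^2<0$. Indeed, $C\cdot D=D^2=0$, so by the Hodge Index Theorem the only alternative is that $C$ has class $jD$ for an integer $j\ge1$. Then $p$ would divide $\rho(C)=j$, which is excluded by the degree as before. By adjunction, $C^2=-2$.

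Suppose now that $\Psef(X_p)=\Psef(X_\ell)$. The class of $C$ spans an extremal ray of negative self-intersection, so this ray contains an irreducible curve $C'$ on $X_\ell$. By adjunction again $C'^2=-2$, so $C'$ and $C$ have the same class. In particular $C'\cdot D_i=0$ for all $i$. Hence $C'$ is none of the $D_i$, and it is disjoint from $D$. By Lemma~\ref{lem:rho}(1), $\rho(C)$ vanishes in characteristic $\ell$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:char}}]
By Lemma~\ref{lem:forget}, it suffices to separate each pair of characteristics for some $n\le12$. Proposition~\ref{prp:simplex} separates $2$ from all other characteristics for $n=8$, and $3$ from all others for $n=10$. For $p\notin\{2,3\}$, Lemma~\ref{lem:size} with $q=2$ and \eqref{eq:retract} give
\[\Psef(X_p)\ =\ \psi\big(\Psef_p(\M{12})\big),\]
where $\psi$ does not depend on $p$. The claim follows from Lemma~\ref{lem:nine}.
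\end{proof}

Although the cone never stabilizes as $p$ grows, each individual class does.

\begin{cor}\label{cor:sets}
The set of characteristics in which a class in $\Pic(\M{n})$ is pseudoeffective is either the set of all characteristics or a finite set of primes. Every finite set of primes occurs, for some $n$.
\end{cor}

\begin{proof}
A class that is pseudoeffective in characteristic zero is so in every characteristic. If it is not, then by the theorem of Boucksom--Demailly--P\u{a}un--Peternell \cite{BDPP} it has negative degree on a family of curves covering a dense subset of $\M{n}$ over $\mathbb C$. Such a family spreads out over a finitely generated ring, and so specializes to a family with the same properties in all but finitely many characteristics. For the last claim, apply Proposition~\ref{prp:simplex} with $r-1$ the product of the given primes.
\end{proof}

\section{Circular sections.}\label{sec:round}

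By Riemann--Roch, the pseudoeffective cone of a surface contains the \emph{positive cone}. This consists of the classes with nonnegative square and nonnegative degree against an ample class. It is well known that for blow-ups of the plane at ten points, part of the round boundary of the positive cone can survive in the boundary of the pseudoeffective cone, see \cite{deFernex}. We obtain the following analogue for the moduli space.

\begin{thm}\label{thm:round}
Let $n\ge 14$. Then some $7$-dimensional rational subspace meets $\Psef_0(\M{n})$ in a circular cone. In particular, $\Psef_0(\M{n})$ has uncountably many extremal rays, and the cone generated by the effective divisors is not closed.
\end{thm}

We need ten points with very small coordinates. The order of the integers takes the place of general position.

\begin{lem}\label{lem:ten}
Let $\mathcal A=\mathcal B=\{1,2,3\}$ and $\mathcal C=\{-1,0,1,2\}$, and let $X$ be the surface of Section~\ref{sec:lines} in characteristic zero. Then some $7$-dimensional rational subspace meets $\Psef(X)$ in a circular cone.
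\end{lem}

\begin{proof}
Let $L$ be the strict transform of the line $x=y+z$, which passes through the points with $a=b=1$ and $c=2$. It is disjoint from $D$, and $L^2=-2$. No other irreducible curve is disjoint from $D$. Indeed, by Lemma~\ref{lem:rho}(1), such a curve of degree $m$ satisfies
\[2m\ \le\ \sum m_a\,a+\sum m'_b\,b\ =\ \sum m''_c\,c\ \le\ 2m.\]
Equality forces its class to be $mL$. It then meets $L$ negatively, so it equals $L$.

The negative of the intersection matrix of $D_1,D_2,D_3$ is the positive definite matrix
\[G=\begin{pmatrix}2&-1&-1\\-1&2&-1\\-1&-1&3\end{pmatrix},\qquad\text{with}\qquad G^{-1}=\frac13\begin{pmatrix}5&4&3\\4&5&3\\3&3&3\end{pmatrix}.\]
Let $W$ be the orthogonal complement of $D_1,D_2,D_3,L$ in $\Pic(X)\otimes\R\cong\R^{11}$. It has signature $(1,6)$, so it meets the positive cone in a circular cone $W^+$. We have $W^+\subset\Psef(X)\cap W$. For the opposite inclusion, it suffices to show that the orthogonal projection $\pr$ onto $W$ takes every irreducible curve $C$ into $W^+$.

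The curves $D_i$ and $L$ project to zero. For any other $C$, the integer vector $\nu=(C\cdot D_i)_i$ is nonnegative and nonzero, and $C\cdot L\ge0$. Hence
\[\pr(C)\ =\ C+\sum_i(G^{-1}\nu)_iD_i+\tfrac12(C\cdot L)L\]
is an effective $\Q$-divisor. By adjunction, $C^2\ge C\cdot D-2\ge-1$. Since every entry of $G^{-1}$ is at least $1$, we obtain
\[\pr(C)^2\ =\ C^2+\nu^{T}G^{-1}\nu+\tfrac12(C\cdot L)^2\ \ge\ 0.\]
Therefore $\pr(C)\in W^+$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:round}}]
Apply Lemma~\ref{lem:size} with $q=3$ to the surface of Lemma~\ref{lem:ten}. By \eqref{eq:retract}, the subspace $\varphi(W)$ meets $\Psef_0(\M{14})$ in $\varphi(W^+)$. Lemma~\ref{lem:forget} extends this to all $n\ge14$.

The cone $\Psef_0(\M{n})$ is closed and contains no line, so each of its points is a finite sum of points on extremal rays. If there were only countably many such rays, it would be a countable union of polyhedral cones, and so would its section $W^+$. Each extremal ray of $W^+$ would be an extremal ray of one of these polyhedral cones. This is impossible, as $W^+$ has uncountably many.

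In particular, some extremal ray of $\Psef_0(\M{n})$ is not rational. Such a ray contains no nonzero sum of classes of prime divisors with nonnegative coefficients, since every term of the sum would lie on it. Hence the effective cone is not closed.
\end{proof}

\section{Remarks, examples and open problems.}\label{sec:rem}

\subsection{The smallest cube.} The first non-boundary divisor is already visible on the square.

\begin{ex}
Let $r=2$. The polynomial $s_1-s_2$ vanishes at the vertices $(0,0)$ and $(1,1)$. The corresponding form $x_2y_1-x_1y_2$ defines a divisor on $\M{6}$, which is a Keel--Vermeire divisor \cite{Vermeire}.
\end{ex}

The pattern of pairs $x_i,y_i$, with transversals indexed by the vertices of a cube, is borrowed from matroid theory, where it describes the circuit-hyperplanes of a spike \cite{Oxley}.

\subsection{Finite generation.} A variety with finitely generated Cox ring has a polyhedral effective cone. Theorem~\ref{thm:round} therefore gives another proof, for $n\ge14$, of the theorem of Castravet and Tevelev that $\M{n}$ is not a Mori dream space in characteristic zero. It does not improve the known range of $n$ for that statement.

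\subsection{The number of points.} We do not claim that the bounds $12$ and $14$ are sharp. Proposition~\ref{prp:simplex} shows that some dependence on the characteristic occurs for $n=8$.

\begin{prb}
What are the least values of $n$ for which the conclusions of Theorems~\ref{thm:char} and~\ref{thm:round} hold?
\end{prb}

\subsection{Positive characteristic.} The proof of Lemma~\ref{lem:ten} uses that $\rho$ vanishes as an integer, and not only modulo $p$. It does not carry over to positive characteristic.

\begin{prb}
Let $p$ be a prime. Does $\Psef_p(\M{n})$ have a circular section for large $n$?
\end{prb}

{\small
\begin{thebibliography}{BDPP13}

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[CLTU23]{CLTU} A.-M.~Castravet, A.~Laface, J.~Tevelev, and L.~Ugaglia, \emph{Blown-up toric surfaces with non-polyhedral effective cone}, J. Reine Angew. Math. \textbf{800} (2023).

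\bibitem[CT13]{CThyper} A.-M.~Castravet and J.~Tevelev, \emph{Hypertrees, projections, and moduli of stable rational curves}, J. Reine Angew. Math. \textbf{675} (2013).

\bibitem[CT15]{CT} A.-M.~Castravet and J.~Tevelev, \emph{$\M{n}$ is not a Mori dream space}, Duke Math. J. \textbf{164} (2015).

\bibitem[Deb01]{Debarre} O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Universitext, Springer, 2001.

\bibitem[dF10]{deFernex} T.~de~Fernex, \emph{On the Mori cone of blow-ups of the plane}, preprint, 2010.

\bibitem[DGJ17]{DGJ} B.~Doran, N.~Giansiracusa, and D.~Jensen, \emph{A simplicial approach to effective divisors in $\M{n}$}, Int. Math. Res. Not. (2017).

\bibitem[GK16]{GK} J.~L.~Gonz\'alez and K.~Karu, \emph{Some non-finitely generated Cox rings}, Compos. Math. \textbf{152} (2016).

\bibitem[Har97]{Harbourne} B.~Harbourne, \emph{Anticanonical rational surfaces}, Trans. Amer. Math. Soc. \textbf{349} (1997).

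\bibitem[HL88]{HL} B.~Harbourne and W.~E.~Lang, \emph{Multiple fibers on rational elliptic surfaces}, Trans. Amer. Math. Soc. \textbf{307} (1988).

\bibitem[Has03]{Hassett} B.~Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. \textbf{173} (2003).

\bibitem[HT02]{HT} B.~Hassett and Y.~Tschinkel, \emph{On the effective cone of the moduli space of pointed rational curves}, Contemp. Math. \textbf{314}, Amer. Math. Soc., 2002.

\bibitem[HKL18]{HKL} J.~Hausen, S.~Keicher, and A.~Laface, \emph{On blowing up the weighted projective plane}, Math. Z. \textbf{290} (2018).

\bibitem[HK00]{HK} Y.~Hu and S.~Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. \textbf{48} (2000).

\bibitem[Kap93]{Kapranov} M.~M.~Kapranov, \emph{Chow quotients of Grassmannians.~I}, I.~M.~Gelfand Seminar, Adv. Soviet Math. \textbf{16}, Amer. Math. Soc., 1993.

\bibitem[Kee92]{Keel} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. \textbf{330} (1992).

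\bibitem[Mn\"e88]{Mnev} N.~E.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. \textbf{1346}, Springer, 1988.

\bibitem[Muk04]{Mukai} S.~Mukai, \emph{Geometric realization of $T$-shaped root systems and counterexamples to Hilbert's fourteenth problem}, Encyclopaedia Math. Sci. \textbf{132}, Springer, 2004.

\bibitem[Mul25]{Mullane} S.~Mullane, \emph{Isoresidual fibrations and the birational geometry of the moduli space of pointed rational curves}, 2025.

\bibitem[Nag59]{Nagata} M.~Nagata, \emph{On the 14-th problem of Hilbert}, Amer. J. Math. \textbf{81} (1959).

\bibitem[Opi16]{Opie} M.~Opie, \emph{Extremal divisors on moduli spaces of rational curves with marked points}, Michigan Math. J. \textbf{65} (2016).

\bibitem[Oxl11]{Oxley} J.~Oxley, \emph{Matroid theory}, second ed., Oxford University Press, 2011.

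\bibitem[Tot08]{Totaro} B.~Totaro, \emph{Hilbert's 14th problem over finite fields and a conjecture on the cone of curves}, Compos. Math. \textbf{144} (2008).

\bibitem[Vak06]{Vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006).

\bibitem[Ver02]{Vermeire} P.~Vermeire, \emph{A counterexample to Fulton's conjecture on $\M{n}$}, J. Algebra \textbf{248} (2002).

\end{thebibliography}}

\end{document}
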